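\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\oB}{\overline{B}}
\newcommand{\bp}{{\mathbf p}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
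\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Mixmaster singularities from smooth vacuum data]
{Mixmaster singularities from open sets of smooth vacuum data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study four dimensional vacuum spacetimes, assuming neither symmetry nor analyticity. We find open sets of smooth initial data whose developments have silent curvature singularities along a set of timelines of Hausdorff dimension three. For generic data in these sets, all of the timelines outside a set of dimension at most two pass through infinitely many Kasner epochs, which follow the Kasner map.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the initial singularity of a vacuum spacetime without symmetries. Subsection \ref{s1.1} recalls the conjectural picture and earlier work on it. Subsection \ref{s1.2} explains the method, and Subsection \ref{s1.3} says what we do and do not establish. The theorems are stated in Subsection \ref{s1.4}, which can be read first.

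\subsection{Scenario} \label{s1.1}

Belinskii, Khalatnikov and Lifshitz (BKL) made two predictions about a generic vacuum singularity \cite{BKL1,BKL2}.
\begin{enumerate}
\item Spatial derivatives become negligible, so that each spatial point evolves like a homogeneous cosmology.
\item This evolution is an unending sequence of Kasner epochs. The exponents of each epoch determine those of the next by the Kasner map.
\end{enumerate}

For homogeneous spacetimes of Bianchi types VIII and IX there is a rigorous theory. Ringstr\"om found the Bianchi IX attractor \cite{Ring1}. Solutions that follow orbits of the Kasner map were constructed in \cite{Beguin,BD,LHWG,RT}, and Brehm proved that particle horizons almost always form \cite{Brehm}.

Without symmetry, the stability theorems concern singularities that do not oscillate. Fournodavlos, Rodnianski and Speck treated the whole subcritical regime \cite{FRS}. There are versions for data with large mean curvature \cite{OPR}, and localized versions \cite{BO,FG}. The subcritical regime requires matter or additional dimensions. For the four dimensional vacuum equations, Fournodavlos and Luk constructed smooth singularities with a Kasner limit at every point \cite{FL}. These are expected to be nongeneric, and Petersen has described the instability of Kasner spacetimes at the linear level \cite{Petersen}.

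Less is known about inhomogeneous oscillations. Berger and Moncrief obtained special examples with a Killing field by transforming Mixmaster solutions \cite{BM}. Li proved that a single bounce occurs for open sets of data within certain symmetry classes \cite{Li1,Li2}.

There are also conditional results. Ringstr\"om derived detailed geometric conclusions from assumptions of silence and bounded normalized geometry \cite{Ring2}. Lott \cite{Lott} considered constant mean curvature foliations with a type-I curvature bound and asymptotically nonpositive spatial scalar curvature. He showed that slow decay of the volume density at a point forces the geometry there to be Kasner-like at most scales. His paper is our starting point. It leaves open whether such curvature bounds, and such a succession of Kasner-like regions, occur for any open set of smooth data.

\subsection{Techniques} \label{s1.2}

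The proof has four ingredients.
\begin{itemize}
\item We solve the equations in a tube around a single timeline. The coordinate radius of the tube shrinks exponentially in logarithmic time, but far more slowly than the particle horizon. The shrinking damps high derivatives, so a first derivative bound in the tube controls all derivatives.
\item The first derivative bound can fail near a spike, where neighboring points bounce at very different times. We show that the points in question lie in thin sublevel sets of Taylor polynomials.
\item The Kasner parameter must stay away from the flat Kasner solution. We use the spatial point to select a good orbit of the Kasner map. The selected points carry a regular measure of dimension greater than two, for which those sublevel sets are small.
\item A timeline might bounce only finitely often. We show that a variation of the initial data then excites the unstable mode of the final Kasner state, so that this behavior has codimension one.
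\end{itemize}

Several ideas come from elsewhere. Scale-invariant frame variables were developed in \cite{UEWE}; see \cite{GG} for well-posedness. Our slicing is a variant of the Bona--Mass\'o slicing \cite{BMSS}. The combination of ODE estimates at low order with energy estimates whose growth rate is independent of the order is central to \cite{FRS}. Shrinking domains are used in \cite{BO,FG}. The treatment of spikes is modeled on Yomdin's use of polynomial approximation \cite{Yomdin}, and Lemma \ref{poly} is a case of an estimate of Kleinbock, Lindenstrauss and Weiss \cite{KLW}. The unstable mode is the linearized Bianchi II solution, as in \cite{Petersen}.

\subsection{Objectives} \label{s1.3}

We want to derive BKL behavior from an open condition on finitely many derivatives of the initial data, with no assumption about the development. In particular, the curvature bound in \cite{Lott} becomes a conclusion along the timelines that we construct, although our foliation does not have constant mean curvature. We know of no earlier proof that the curvature blows up at a silent singularity for an open set of smooth four dimensional vacuum data. The same goes for the generic occurrence of infinitely many bounces in such a set.

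We do not prove the full BKL conjecture. Our set of timelines has full Hausdorff dimension but Lebesgue measure zero, because the Kasner parameters that we select have bounded continued fraction expansions. We make no claim about the other timelines.

\subsection{Main results} \label{s1.4}

A vacuum datum on a connected $3$-manifold $X$ is a smooth solution $(h,K)$ of the vacuum constraint equations. If $X$ is closed, let $\cV(X)$ be the space of vacuum data with the $C^\infty$-topology. If $X=\R^3$, let $\cV(X)$ consist of the vacuum data that are asymptotically flat in a fixed weighted H\"older norm. We then use that norm together with smooth convergence on compact sets. Both spaces are completely metrizable. A subset is residual if it contains a countable intersection of dense open sets.

We will foliate a region in the past of $X$, inside the maximal globally hyperbolic development, so that
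\begin{equation} \label{metric}
g=-L^2d\tau^2+h(\tau),\qquad \partial_\tau h=-2LK .
\end{equation}
The time $\tau$ increases toward the past, so an expanding spacetime has $H=\Tr_hK>0$. The timeline through $x\in X$ is the curve $\gamma_x(\tau)=(\tau,x)$. Let $R$ be the scalar curvature of $h(\tau)$. As in \cite{Lott}, $|\Rm|_T$ is the norm of the spacetime curvature in an orthonormal frame adapted to the foliation.

\begin{definition} \label{defbkl}
A timeline $\gamma_x$, defined for all large $\tau$, is a BKL timeline if the remaining proper time $t$ is finite and, for some $c,C>0$, the following hold along $\gamma_x$ as $\tau\to\infty$.
\begin{enumerate}
\item We have $c\le tH\le C$ and $|\Rm|_T\le Ct^{-2}$, while
$\limsup t^4R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}>0$.
\item The causal future of $\gamma_x$ meets the time-$\tau$ slice in a set of coordinate diameter $O(t^c)$.
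\item The scale-invariant variables $(k,n)$ of (\ref{vars}) satisfy the homogeneous equations (\ref{ode}) up to errors $O(t^c)$, and lie within $O(t^c)$ of the states of Bianchi type I or II. Their scale-invariant spatial derivatives are $O(t^c)$.
\end{enumerate}
\end{definition}

Condition (2) is what we mean by silence. The nonflat Kasner exponents and the Kasner map are
\begin{equation}
p(u)=\frac{(-u,\;1+u,\;u+u^2)}{1+u+u^2}\quad (u\ge1),\qquad
\kappa(u)=\max\left(u-1,\frac1{u-1}\right)\quad(u>1).
\end{equation}
Let $p_x(\tau)$ be the eigenvalues of $K/H$ at $(\tau,x)$, in increasing order.

\begin{definition} \label{defosc}
A BKL timeline is convergent if $p_x(\tau)$ tends to some $p(u)$. It is oscillatory if there are an irrational $u>1$, constants $c,C>0$ and times $0<\tau_1<\tau_2<\dots$, with $\tau_{m+1}\ge(1+c)\tau_m$, such that $R/H^2\le-c$ at each $(\tau_m,x)$ and
\begin{equation} \label{epochs}
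|p_x(\tau)-p(\kappa^m(u))|\le Ce^{-c\min(\tau-\tau_m,\;\tau_{m+1}-\tau)}
\qquad\text{for }\tau\in[\tau_m,\tau_{m+1}].
\end{equation}
\end{definition}

Thus an oscillatory timeline has infinitely many Kasner epochs of growing length. They are separated by bounces at which the spatial curvature is significant, and they follow one exact orbit of $\kappa$.

\begin{theorem} \label{thm1}
Let $X$ be any closed $3$-manifold, or $\R^3$. There are a nonempty open set $\cU\subset\cV(X)$ and a residual subset $\cU'\subset\cU$ with the following properties.
\begin{enumerate}
\item[(a)] For every datum in $\cU$ there are a region (\ref{metric}) in its development, and a set $G\subset X$ of Hausdorff dimension three, such that $\gamma_x$ is a BKL timeline for all $x\in G$. Each of these timelines is convergent or oscillatory.
\item[(b)] For every datum in $\cU'$, the region and $G$ can be chosen so that $\gamma_x$ is oscillatory for all $x\in G$ outside a set of Hausdorff dimension at most two.
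\end{enumerate}
\end{theorem}

On a closed manifold, such data arise when the mean curvature is large. Let $\bar h$ be a metric on $X$ and let $\sigma\not\equiv0$ be a symmetric $2$-tensor that is trace-free and divergence-free for $\bar h$. For each constant $H>0$, the conformal method gives a unique vacuum datum
\begin{equation} \label{conf}
D_H=\left(\psi^4\bar h,\;\psi^{-2}\sigma+\tfrac13H\psi^4\bar h\right)
\end{equation}
with $\psi>0$ \cite{Isenberg}.

\begin{theorem} \label{thm2}
Suppose that $\det_{\bar h}\sigma/|\sigma|^3$ is not locally constant on $\{\sigma\ne0\}$. Then there is an $m<\infty$ so that for all large $H$, conclusion (a) of Theorem \ref{thm1} holds on a $C^m$-neighborhood of $D_H$ in $\cV(X)$. If $\bar h$ has no nonzero conformal Killing field then conclusion (b) holds on such a neighborhood as well.
\end{theorem}

Both theorems follow from a criterion on a single coordinate ball, Definition \ref{prep}.

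Section \ref{sec2} sets up the equations. In Section \ref{sec3} we construct the BKL timelines, and in Section \ref{sec4} we prove that they generically oscillate. Section \ref{sec5} gives examples that satisfy the criterion and completes the proofs of the theorems.

\section{Einstein flows on tubes} \label{sec2}

In this section we fix the gauge, prove an energy estimate and collect facts about homogeneous solutions. We write $B_\rho\subset\R^3$ for the open ball of radius $\rho$ about the origin, and $B=B_1$.

\subsection{Scale-invariant variables}

A \emph{framed datum} is a vacuum datum together with a positive function $L$ and an orthonormal frame $\{e_i\}$. A \emph{flow} is a smooth vacuum metric (\ref{metric}), with orthonormal frames on the slices, such that
\begin{equation} \label{gauge}
\partial_\tau\log L=1-2LH,\qquad \partial_\tau e_i=LK_{ij}e_j .
\end{equation}
Tensor components refer to this frame. Define
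\begin{equation} \label{vars}
k=LK,\quad E_i=Le_i,\quad a_i=e_iL,\quad
L[e_i,e_j]=\epsilon_{ijl}\,(n_{lm}+\epsilon_{lmp}b_p)\,e_m,
\end{equation}
with $n$ symmetric. Put
\[
\theta=\Tr k,\qquad P=k+(1-2\theta)I,\qquad z=(k,n),\qquad U=(k,n,a,b).
\]
We regard $E$ as the matrix of coordinate components of the $E_i$. Neither $U$ nor $E$ changes when $g$ is multiplied by a constant. Let
\[
S(n)=2n^2-(\Tr n)n-\left(|n|^2-\tfrac12(\Tr n)^2\right)I .
\]
Below, $\langle EU\rangle$ denotes a linear combination of the derivatives $E_iU$, and $*$ denotes a bilinear expression, both with constant coefficients.

\begin{lemma} \label{eqs}
A flow satisfies
\begin{equation} \label{sys}
\begin{aligned}
&\partial_\tau E=PE,\qquad \partial_\tau a=Pa+\langle EU\rangle,\qquad \partial_\tau b=Pb+\langle EU\rangle,\\
&\partial_\tau n=(1-\theta)n-kn-nk+\langle EU\rangle,\\
&\partial_\tau k=(1-\theta)k+S(n)+(a,b)*(n,a,b)+\langle EU\rangle .
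\end{aligned}
\end{equation}
Both $\theta^2-|k|^2+\Tr S(n)$ and $[k,n]$ have the form $(a,b)*U+\langle EU\rangle$. A flow also satisfies
\begin{equation} \label{symm}
\partial_\tau U=B^iE_iU+F(U),
\end{equation}
where $F$ is a quadratic polynomial and the constant matrices $B^i$ are symmetric for a fixed inner product.
\end{lemma}

\begin{proof}
Put ${\mathsf c}_{lm}=n_{lm}+\epsilon_{lmp}b_p$ and $(\curl A)_{lm}=\epsilon_{lij}E_iA_{jm}$. The evolution equation for $K$, along with (\ref{gauge}), gives $\partial_\tau E=PE$ and
\begin{align*}
\partial_\tau k&=(1-\theta)k+L^2\Ric_h-L\nabla^2L,\\
\partial_\tau{\mathsf c}&=(1-\theta){\mathsf c}-k{\mathsf c}-{\mathsf c}k+\curl k,\qquad
\partial_\tau a_i=(Pa)_i-2E_i\theta .
\end{align*}
We separate ${\mathsf c}$ into its symmetric and antisymmetric parts. The terms of $L^2\Ric_h$ that contain none of $a$, $b$, $EU$ are given by the formula for the Ricci tensor of a unimodular Lie group, which is $S(n)$. The corresponding terms of $L^2(\dv K-dH)_p$ are $\epsilon_{plm}(kn)_{lm}$. This gives (\ref{sys}), and the next assertion follows from the constraints.

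Define $\Gamma$ by $L\,h(\nabla_{e_i}e_j,e_l)=\epsilon_{jlm}\Gamma_{im}$, so that $\Gamma=\frac12(\Tr{\mathsf c})I-{\mathsf c}^T$. Write $\equiv$ for equality modulo polynomials in $U$ of degree at most two. We have $L^2\Ric_h\equiv(\curl\Gamma)^T-(\Tr\curl\Gamma)I$. The Hamiltonian constraint therefore gives $\Tr\curl\Gamma\equiv0$. The momentum constraint gives $E_i\theta\equiv E_jk_{ij}$, or equivalently $\curl k\equiv(\curl k)^T$. Also $\Tr\curl k=0$. Hence
\[
\partial_\tau k_{ij}\equiv(\curl\Gamma)_{(ij)}-E_{(i}a_{j)},\qquad
\partial_\tau\Gamma\equiv-\curl k,\qquad
\partial_\tau a_i\equiv-2E_jk_{ij}.
\]
This system is symmetric for $|k|^2+|\Gamma|^2+\frac12|a|^2$.
\end{proof}

The equation for $n$ implies that its cofactor matrix satisfies
\begin{equation} \label{cof}
\partial_\tau\cof n=P\cof n+(\cof n)P+n*\langle EU\rangle .
\end{equation}
The same matrix $P$ thus governs $E$, $a$, $b$ and $\cof n$.

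\subsection{Tubes}

A \emph{tube} with center $x$ and rate $\delta\in(0,1]$ is a region $\{(\tau,y):|y-x|\le r(\tau)\}$ over a time interval, where $r(\tau)$ is a positive multiple of $e^{-\delta\tau}$. On a tube we use the coordinate $\xi=(y-x)/r(\tau)\in\oB$ and the unknown $W=(U,\hE)$, where $\hE=E/r$. Unless otherwise indicated, $\partial$ and all norms of $W$ refer to $\xi$. In these coordinates
\begin{equation} \label{resc}
(\partial_\tau+\delta\xi\cdot\partial)U=B^i\hE_i^j\partial_jU+F(U),\qquad
(\partial_\tau+\delta\xi\cdot\partial)\hE=(P+\delta)\hE .
\end{equation}
A flow on a tube is \emph{admissible} if $|\hE|<c_0\delta$. Here $c_0>0$ is a numerical constant, so small that the lateral boundary moves inward faster than light and faster than the characteristics of (\ref{symm}). Boundary terms in energy estimates then have a favorable sign.

\begin{lemma} \label{local}
A framed datum on a closed ball with $|\hE|<c_0\delta$ has a unique admissible flow on a short tube. It continues as long as $\sup|\hE|$ stays away from $c_0\delta$ and each $C^m$-norm of $W$ stays bounded. Existence on a given compact tube is an open condition on the datum, and the flow depends continuously on the datum and smoothly on parameters. The same statements hold for tubes that shrink in the direction of decreasing $\tau$.
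\end{lemma}

\begin{proof}
Extend the datum smoothly beyond the ball, ignoring the constraints, and solve the reduced Einstein equations in wave coordinates. The resulting metric is vacuum in the domain of dependence of the ball. With $e_0$ the unit normal to the level sets of $\tau$, the first equation of (\ref{gauge}) is
\[
-\operatorname{Hess}_g\tau(e_0,e_0)+2\sum_i\operatorname{Hess}_g\tau(e_i,e_i)=-g(\nabla\tau,\nabla\tau).
\]
This is a quasilinear wave equation for $\tau$, whose Cauchy data are determined by $L$. We solve it and transport the coordinates and the frame along the normal curves. A short tube lies in the domain of dependence, so we obtain a flow on it. Under the stated bounds the flow has a smooth limit at the final time, and we can repeat the construction. Uniqueness, stability and smooth dependence follow from the usual energy estimates for the symmetric hyperbolic system (\ref{resc}).
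\end{proof}

By finite speed of propagation, admissible flows of the same datum agree where their tubes overlap. A future-directed causal curve in the interior of an admissible tube stays there until it reaches the first slice. A union of such interiors is therefore a globally hyperbolic past development of an open subset of the initial slice. It embeds in the maximal development.

\begin{lemma} \label{energy}
Given $\delta$ and $\Lambda$, there is an $N$ with the following property. If an admissible flow on a tube starting at time $\tau_0$ has $\|W\|_{C^1}\le\Lambda$ and $\int\|\partial\hE\|_\infty\,d\tau\le\Lambda'$, then for each $m\ge N$,
\[
\|W(\tau)\|_{H^m}\le C(m,\delta,\Lambda,\Lambda')\,\big(1+\|W(\tau_0)\|_{H^m}\big).
\]
\end{lemma}

\begin{proof}
Let $f=\|\partial^mW\|_{L^2}$, and apply $\partial^m$ to (\ref{resc}). Commuting with $\delta\xi\cdot\partial$ contributes $-m\delta f$ to $f'$. Integration by parts, and the terms in which all $m$ derivatives fall on one factor, contribute at most $Af$. Here $A=A(\Lambda)$ is independent of $m$.

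By the Gagliardo--Nirenberg inequalities, the other terms from $F(U)$ and $P\hE$ are bounded by $C\|W\|_{H^{m-1}}\le f+C$. There remain the terms $\partial^j\hE\,\partial^{m+1-j}U$ with $1\le j\le m-1$. With $\vartheta=\frac{j-1}{m-1}<1$, their norms are at most
\[
C\big(\|\partial\hE\|_\infty\|W\|_{H^m}\big)^{1-\vartheta}\big(\|\partial U\|_\infty\|W\|_{H^m}\big)^{\vartheta}.
\]
Young's inequality now gives $f'\le(A+2-m\delta+C\|\partial\hE\|_\infty)f+C$. Take $N\delta\ge A+3$.
\end{proof}

\subsection{Homogeneous flows}

Dropping $a$, $b$ and $EU$ from (\ref{sys}) gives
\begin{equation} \label{ode}
\dot k=(1-\theta)k+S(n),\qquad \dot n=(1-\theta)n-kn-nk .
\end{equation}
Let $Z$ be this vector field and let $\Phi_T$ be its flow. The relevant states of Bianchi type I or II are
\begin{equation} \label{param}
\begin{aligned}
k&=\rho^{-1}O\diag(-\cos\psi,\;u^{-1}+\cos\psi,\;u+\cos\psi)O^T,\\
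n&=\rho^{-1}O\diag(2\sin\psi,0,0)O^T,
\end{aligned}
\end{equation}
where $O\in\SO(3)$, $u\ge1$, $\rho>0$ and $\psi\in[-\pi,\pi]$. Substitution shows that (\ref{ode}) is solved by keeping $O$ and $u$ constant and taking
\begin{equation} \label{red}
\dot\psi=2\rho^{-1}\sin\psi,\qquad \dot\rho=-\rho+u+u^{-1}+\cos\psi .
\end{equation}
If $q=\log|\tan(\psi/2)|$ then $\dot q=2/\rho$ and $\cos\psi=-\tanh q$.

The eigenvalues of $k/\theta$ are $p(u)$ at $\psi=0$ and $p(\kappa(u))$ at $\psi=\pm\pi$. A state with $n=0$ and exponents $p(v)$ can be written in the form (\ref{param}) with $u=v$, $1+v$ or $1+v^{-1}$, according to which eigenvector is listed first. If also $\theta=1$, we call it a \emph{Kasner equilibrium} with parameter $v$. We identify a state $z$ with the value of $W$ that has $a=b=0$ and $\hE=0$.

For $M\ge2$, let $\cC_M$ be the set of infinite continued fractions $[a_0;a_1,\dots]$ with all $a_i\in\{1,\dots,M\}$. It is a compact subset of $(1,\infty)\setminus\{2\}$, with $\kappa(\cC_M)\subset\cC_M$ and $\kappa^{-1}(\cC_M)\subset\cC_{M+1}$. Its dimension $d_M$ is positive and tends to one \cite{Jarnik}. The $d_M$-dimensional Hausdorff measure on $\cC_M$ is Ahlfors regular \cite{MU}. This means that a ball of radius $s\le1$, centered in the set, has measure comparable to $s^{d_M}$.

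Fix $M$ and a compact neighborhood $J$ of $\cC_{M+2}$ in $(1,\infty)\setminus\{2\}$. Define compact sets of states (\ref{param}) by
\[
\cA=\{u\in J,\ \tfrac12\le\theta\le3\},\qquad
\cA_0=\{u\in\cC_{M+1},\ \tfrac47\le\theta\le2\}.
\]
On these states $\dot\theta=\theta(1-2\theta)+|k|^2$ and $\frac13\theta^2\le|k|^2\le\theta^2$. Hence
\begin{equation} \label{theta}
\theta(1-\tfrac53\theta)\le\dot\theta\le\theta(1-\theta),
\end{equation}
and $\cA$ is forward invariant.

\begin{lemma} \label{homog}
There are positive constants $T_0$, $\eta_0$, $C$ and a rational $\delta\in(0,1)$, depending on $M$, such that the following hold.
\begin{enumerate}
\item[(a)] Along any orbit segment of duration $T_0$ in $\cA$, the integral of the largest eigenvalue of $P$ is at most $-201\delta T_0$.
\item[(b)] If $z,z'\in\cA$ satisfy $|k-k'|\le\epsilon$ and $|n-n'|\le\epsilon|n|$ then $|\Phi_Tz-\Phi_Tz'|\le C(1+T)\epsilon$ for all $T\ge0$.
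\item[(c)] If $\dist(z,\cA_0)\le\eta_0$ then
\[
\dist(z,\cA)^2\le C\big(|\cof n|+|[k,n]|+|\theta^2-|k|^2+\Tr S(n)|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $\cA$, the variable $\rho$ lies between positive constants. By (\ref{red}), each orbit spends all but a uniformly bounded time in any given neighborhood of the equilibria. At an equilibrium with exponents $p_1\le p_2\le p_3$, the largest eigenvalue of $P$ is $p_3-1$. This is uniformly negative on the equilibria of $\cA$.

(b) We may assume that $\epsilon$ is small. If $n=0$ then $n'=0$. In this case $k/\theta$ is constant and $\dot\theta=\theta(1-\theta)$, so the claim is clear. Otherwise the images of $n$ and $n'$ are $O(\epsilon)$-close lines. The two eigenvalues of $k$ on the orthogonal plane are separated, since $1\notin J$. Thus the parameters $O,u,\rho,\cos\psi$ of the two states can be chosen $O(\epsilon)$-close, with $\sin\psi'/\sin\psi=1+O(\epsilon)$. It follows that $q-q'=O(\epsilon)$.

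The differences $\Delta q$ and $\Delta\rho$ along the two orbits satisfy
\[
|\Delta q|'\le C_1|\Delta\rho|,\qquad |\Delta\rho|'\le-|\Delta\rho|+C\epsilon+f|\Delta q|,
\]
where $f=\int_0^1\cosh^{-2}((1-\vartheta)q+\vartheta q')\,d\vartheta$. The time integral of $f$ is uniformly bounded, because $q$ and $q'$ both increase at a definite rate. Gronwall's inequality for $|\Delta q|+C_1|\Delta\rho|$ proves (b).

(c) Let $\epsilon$ be the sum in parentheses, so that $\epsilon\le C\eta_0$. If $|n|$ is below a small fixed constant then $k$ has separated eigenvalues. In an eigenframe of $k$, the off-diagonal entries of $n$ are $O(\epsilon)$. The bound on $\cof n$ then shows that all diagonal entries but one are $O(\epsilon^{1/2})$. If $|n|$ is above that constant then two eigenvalues of $n$ are $O(\epsilon)$, and the remaining eigenvector is an eigenvector of $k$ up to $O(\epsilon)$.

In both cases, a change of size $O(\epsilon^{1/2})$ makes $k$ diagonal and $n=\diag(n_1,0,0)$ in some frame. The equation $\theta^2-|k|^2+\Tr S(n)=0$ now reads
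\[
(k_1+k_2)(k_1+k_3)=k_1^2+n_1^2/4 .
\]
Any two eigenvalues of $k$ have a positive sum on $\cA_0$. We can therefore satisfy this equation by changing $k_3$ by $O(\epsilon^{1/2})$. The result has the form (\ref{param}) and is close to $\cA_0$. Every representation of a point of $\cA_0$ has $u\in\cC_{M+2}$. By compactness, the result lies in $\cA$ if $\eta_0$ is small.
\end{proof}

We also need to read off the Kasner parameter smoothly near $\cA$. Near $\cA\cap\{n=0\}$, the matrix $k$ has eigenvalues $k_1<0<k_2<k_3$. Using its eigenframe, put
\begin{equation} \label{w0}
w_0=\left(\frac{k_1+k_3-g_2}{k_1+k_2-g_3}\right)^{1/2},\qquad g_i=\sqrt{4k_i^2+n_{ii}^2}-2k_i .
\end{equation}
This smooth function does not depend on $M$. By (\ref{param}), its value on $\cA$ is $u$ when $\psi$ is near $0$, and is $\kappa(u)$ when $\psi$ is near $\pm\pi$.

Let $\omega=|n|/\theta$. For small $\omega_1>0$, the set $\cA\cap\{\omega_1/2\le\omega\le4\omega_1\}$ consists of three disjoint compact parts. On the \emph{outgoing} part, $\psi$ is near $0$ and $Z\omega>0$. On the two \emph{incoming} parts, $\psi$ is near $\pm\pi$ and $Z\omega<0$; they are distinguished by $u>2$ and $u<2$. We have $u=\beta(w_0)$, where $\beta(v)$ is $v$, $1+v$ and $1+v^{-1}$ on the respective parts. Away from $n=0$, the function $u$ extends smoothly off $\cA$, through the formula
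\[
u+u^{-1}=\frac{\theta+k_1}{\sqrt{k_1^2+(\Tr n)^2/4}},\qquad\text{where now }k_1=\frac{\Tr(kn)}{\Tr n}.
\]

On a small neighborhood of $\cA$, define $w$ to be $w_0$ where $\omega<\omega_1$, to be $\beta(w_0)$ where $\omega_1\le\omega\le2\omega_1$, and to be this extension of $u$ where $\omega\ge3\omega_1$. Interpolate with a cutoff in the remaining range. Then $w>1$, and $w$ is smooth except at the incoming parts of $\{\omega=\omega_1\}$. When an orbit crosses there, $w$ jumps to $\kappa(w)$. Each smooth piece of $w$ satisfies $Zw=0$ on $\cA$.

\section{Asymptotic geometry} \label{sec3}

In this section we construct BKL timelines. We first obtain a set of dimension $2+d_M$, and improve this to three in Subsection \ref{s3.6}.

\subsection{Prepared data}

Fix $M\ge2$, and take $\delta$ from Lemma \ref{homog}. Let $\Lambda_0$ be a Lipschitz constant for $Z$ on a ball containing the unit neighborhood of $\cA$. Put $\nu=\min(\frac1{10},\frac{\delta}{2\Lambda_0})$. Let $\eta<\min(1,\eta_0,c_0\delta)$ be a small positive constant, depending only on $M$. It is to be small enough that $w$ is defined within $\eta$ of $\cA$, that $\omega<\omega_1$ within $\eta$ of the equilibria in $\cA$, and that the first step of Lemma \ref{decay} works. Finally, choose $N\ge2+4/\nu$ so that Lemma \ref{energy} applies to flows satisfying
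\begin{equation} \label{boot}
\dist(W,\cA_0)\le\eta,\qquad|\partial W|\le1 .
\end{equation}

\begin{definition} \label{prep}
A framed datum on $\oB$ is $(M,\Lambda,\epsilon)$-prepared if the following hold.
\begin{enumerate}
\item $\|(U,E)\|_{C^N}<\Lambda$.
\item $\|E\|_{C^1}+\sup\left(|a|+|b|+|\cof n|\right)<\epsilon$.
\item $\sup|U-U_*|<\eta/2$ for some Kasner equilibrium $U_*$ with parameter in $\cC_M$.
\item The function $w_0(z)$ takes a value in $\cC_M$ somewhere in $B_{1/4}$. There is a constant covector $\ell$, of length $\lambda\in(\epsilon^{1/6},1)$, such that $\sup|d(w_0(z))-\ell|<\lambda/10$.
\end{enumerate}
\end{definition}

These conditions are open in the $C^N$-topology of $(U,E)$. They say that the datum is close to a slowly varying field of Kasner data, whose exponents are not constant.

\begin{proposition} \label{main}
Given $M$ and $\Lambda$, let $\epsilon$ be sufficiently small. For each $(M,\Lambda,\epsilon)$-prepared datum there is a set $G\subset\oB_{1/2}$, of Hausdorff dimension at least $2+d_M$, with the following properties. For $x\in G$ the flow exists on an infinite tube with center $x$ and rate $\delta$, which starts inside $B_{3/4}$ and has $|\hE|\le c_0\delta/4$. The curve $\gamma_x$ is a BKL timeline. Either it is oscillatory, or $W$ converges exponentially in $C^1$ to a Kasner equilibrium with $p_3\le1-2\delta$.
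\end{proposition}

We call a framed datum \emph{prepared} if the proposition applies to it. The proof occupies the next four subsections, in which constants depend only on $M$ and $\Lambda$.

Put $r=r(\tau)=e^{-\delta\tau}$. Translate time so that the datum is given at the time $\tau_0$ for which $r_0=r(\tau_0)$ satisfies $r_0^{101}=\epsilon$. Thus $\tau_0$ is as large as we wish, and $\lambda>r_0^{17}$.

For $x\in\oB_{1/2}$, consider the tube with center $x$ and radius $r(\tau)$. At time $\tau_0$, the inequalities (\ref{boot}) are strict and $\|W\|_{H^N}\le C$. Let $T(x)\in(\tau_0,\infty]$ be the supremum of the times up to which the flow exists on this tube and satisfies (\ref{boot}). We want to show that $T(x)=\infty$ for many $x$.

\subsection{Decay of the inhomogeneous terms}

A \emph{window} is an interval $[\tau',\tau]\subset[\tau_0,\infty)$ of length at most $\nu\tau+1$. Derivatives along timelines are taken at fixed $y$.

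\begin{lemma} \label{decay}
On the tube about $x$, up to time $T(x)$, we have $\frac47\le\theta\le2$ and
\begin{equation} \label{small}
|\hE|+|\partial\hE|+|EU|+|a|+|b|\le Cr^{100},\qquad
\dist(z,\cA)\le Cr^{50},\qquad \|W\|_{H^N}\le C .
\end{equation}
If $(\tau,y)$ is in this tube, $[\tau',\tau]$ is a window and $\bar z\in\cA$, then for $\tau''\in[\tau',\tau]$,
\begin{equation} \label{shadow}
|z(\tau'',y)-\Phi_{\tau''-\tau'}\bar z|\le Cr(\tau)^{-1/2}|z(\tau',y)-\bar z|+r(\tau)^{40}.
\end{equation}
If $T(x)<\infty$ then the flow extends past $T(x)$, and equality holds somewhere in (\ref{boot}) at that time.
\end{lemma}

\begin{proof}
If $(\tau,y)$ lies in the tube then so does the earlier part of its timeline. By (\ref{sys}) and (\ref{boot}), we have $\partial_\tau z=Z(z)+O(\eta)$ there. On any interval of length $T_0$, the curve $z$ is thus $O(\eta)$-close to an orbit in $\cA$, with a constant depending only on $M$. For small $\eta$, Lemma \ref{homog}(a) shows that solutions of $\partial_\tau v=Pv$ obey
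\[
|v(\tau)|\le C\,(r(\tau)/r(\tau'))^{200}\,|v(\tau')|\qquad\text{for all }\tau\ge\tau' .
\]
Hence $|E|\le Cr^{101}$. Since $|\partial_yU|\le r^{-1}$, Duhamel's formula gives $|\partial_yE|\le Cr^{100}$. Note that $\partial\hE=\partial_yE$. Also $|EU|\le Cr^{100}$, so (\ref{sys}) and (\ref{cof}) give the same bound for $a$, $b$ and $\cof n$. The constraints in Lemma \ref{eqs}, with Lemma \ref{homog}(c), then bound $\dist(z,\cA)$. Lemma \ref{energy} gives the $H^N$-bound.

Inequality (\ref{theta}) now holds up to $O(r^{50})$, which keeps $\theta$ in $[\frac47,2]$. On a window, $e^{\Lambda_0(\tau-\tau')}\le Cr(\tau)^{-1/2}$ and $r(\tau')\le Cr(\tau)^{9/10}$. Gronwall's inequality gives (\ref{shadow}). The last statement follows from Lemmas \ref{local} and \ref{energy}.
\end{proof}

Take $\bar z$ to be a nearest point of $\cA$ to $z(\tau',y)$. Then (\ref{shadow}) shows that $z$ stays within $2r(\tau)^{40}$ of a single orbit in $\cA$ throughout the window. We call this the \emph{comparison orbit}.

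\subsection{The Kasner parameter}

By Lemma \ref{decay}, along a timeline the curve $z$ crosses $\{\omega=\omega_1\}$ transversally. It crosses upward near the outgoing part and downward near the incoming parts. Call a downward crossing a \emph{jump}.

A window contains at most one jump. Indeed, after a jump the comparison orbit has $\psi$ near $\pm\pi$ and does not return to the outgoing part, so there is no further upward crossing in the window. The number $m$ of jumps before time $\tau$ is therefore at most $C\log\tau$.

Let $\beta_1,\dots,\beta_m$ be the inverse branches of $\kappa$ associated to the successive jumps along the timeline of $y$. Put
\[
\phi(\tau,y)=\beta_1\circ\dots\circ\beta_m\big(w(z(\tau,y))\big).
\]
Then $w=\kappa^m(\phi)$ and $\phi(\tau_0,\cdot)=w_0(z)$. By transversality and the definition of $w$, the function $\phi$ is smooth on the tube. It does not depend on the choice of tube containing $(\tau,y)$.

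The composition $\beta_1\circ\dots\circ\beta_m$ is a M\"obius map with nonnegative integer entries and determinant $\pm1$. On $[1,\infty)$, its first and second derivatives are thus bounded by $1$ and $2$. Since $Zw=0$ on $\cA$, we obtain from (\ref{small}) that $|\partial_\tau\phi|\le Cr^{50}$ and $|\partial_y^2\phi|\le Cr^{-2}$. Let $\tau_0\le\tau'\le\tau\le\tau'+1$. By interpolation, on the time-$\tau$ slice of the tube,
\begin{equation} \label{incr}
|\phi(\tau,\cdot)-\phi(\tau',\cdot)|\le Cr^{50},\qquad
|\partial_y\phi(\tau,\cdot)-\partial_y\phi(\tau',\cdot)|\le Cr^{24}.
\end{equation}

\begin{lemma} \label{select}
There is a function $u_\infty:\R^3\to\R$ with the following properties, where $\Sigma=u_\infty^{-1}(\cC_M)$.
\begin{enumerate}
\item[(a)] The set $\Sigma$ is the support of a measure $\mu$ with $C^{-1}s^{2+d_M}\le\mu(B(x,s))\le Cs^{2+d_M}$ for $x\in\Sigma$ and $s\le1$. Also $\mu(B_{1/2})\ge C^{-1}$.
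\item[(b)] If $x\in\Sigma\cap\oB_{1/2}$ and $\tau\le T(x)$, then at $(\tau,x)$,
\begin{equation} \label{track}
|w-\kappa^m(u_\infty(x))|\le r^{49},\qquad \dist(z,\cA_0)\le Cr^{49}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$, consider $f_j=\phi(\tau_0+j,\cdot)-\phi(\tau_0+j-1,\cdot)$ on the set $\{x:T(x)\ge\tau_0+j\}$. With $r=r(\tau_0+j)$, it is bounded by $Cr^{50}$ and has Lipschitz constant at most $Cr^{24}$. To see the latter, use the second inequality of (\ref{incr}) for points at distance at most $r$, and the first for other pairs. Extend $f_j$ to $\oB$ with the same two bounds, and put $u_\infty=\phi(\tau_0,\cdot)+\sum_jf_j$. Then
\begin{equation} \label{uinf}
|u_\infty(x)-\phi(\tau,x)|\le Cr(\tau)^{50}\qquad\text{for }\tau\le T(x).
\end{equation}

Rotate coordinates so that $\ell=\lambda\,dx^1$. The function $u_\infty-\lambda x^1$ has Lipschitz constant at most $\lambda/10+Cr_0^{24}\le\lambda/2$. Extend it to $\R^3$ with this bound. Then $x\mapsto(u_\infty/\lambda,x^2,x^3)$ is a $2$-biLipschitz homeomorphism of $\R^3$. Let $\mu$ be the pullback of the product of Hausdorff measure on $\lambda^{-1}\cC_M$ and Lebesgue measure on $\R^2$. It is regular with uniform constants, since $\lambda<1$. By Definition \ref{prep}(4), the set $\Sigma$ meets $B_{1/3}$. This proves (a).

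The map $\kappa$ preserves $\cC_M$ and is Lipschitz near it. As $m\le C\log\tau$, applying $\kappa$ repeatedly to (\ref{uinf}) gives an error of at most $C\tau^Cr^{50}\le r^{49}$. A nearest point of $\cA$ to $z$ therefore has its parameter $u$ within $Cr^{49}$ of $\cC_M\cup\kappa^{-1}(\cC_M)\subset\cC_{M+1}$. Together with the bounds on $\theta$, this proves (b).
\end{proof}

\subsection{Removing spikes}

Put $d=d_M$. The next lemma is where we use that $\mu$ has dimension greater than two.

\begin{lemma} \label{poly}
There is an $\alpha>0$ with the following property. Let $Q$ be a matrix-valued polynomial of degree at most $N$. Let $x_0\in\Sigma$ and $\varrho\le1$, and put $\|Q\|=\sup_{B(x_0,2\varrho)}|Q|$. Then for $\gamma>0$,
\[
\mu\{x\in B(x_0,\varrho):|Q(x)|<\gamma\|Q\|\}\le C\gamma^\alpha\varrho^{2+d}.
\]
\end{lemma}

\begin{proof}
We may rescale so that $\varrho=\|Q\|=1$, and assume that $\gamma$ is small. The intersection of a ball of radius $s$ with a slab of width $\vartheta s$ is covered by $C\vartheta^{-2}$ balls of radius $\vartheta s$. Its measure is thus at most $C\vartheta^ds^{2+d}$.

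Put $\gamma_i=\gamma^{3^{-i}}$. On $B(x_0,2)$, all derivatives of $Q$ are bounded, and at each point some derivative of order at most $N$ is bounded below. At a point where $|Q|<\gamma$, we can therefore find $i<N$, and a component $f$ of an $i$-th derivative of $Q$, such that
\[
|f|<\gamma_i=\gamma_{i+1}^3,\qquad|df|\ge\gamma_{i+1}.
\]
Fix $i$ and $f$, and put $s=\gamma_{i+1}^{3/2}$. The points of $\Sigma\cap B(x_0,1)$ satisfying these inequalities can be covered by $Cs^{-2-d}$ balls of radius $s$ centered at such points. In each ball, Taylor's formula confines $\{|f|<\gamma_i\}$ to a slab of width $C\gamma_{i+1}^{1/2}s$. The total measure is at most $C\gamma_{i+1}^{d/2}$. We can take $\alpha=3^{-N}d/2$.
\end{proof}

\begin{lemma} \label{good}
There is a set $G\subset\Sigma\cap\oB_{1/2}$ with $\mu(G)>0$ such that for each $x\in G$ we have $T(x)=\infty$, and $|\partial W|\le Cr^{\nu/10}$ on the tube about $x$.
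\end{lemma}

\begin{proof}
Let $j$ be an integer with $\tau'=(1-\nu)j\ge\tau_0$. We use a scale between $r(j)$ and $r(\tau')=r(j)^{1-\nu}$, namely $\varrho=r(j)^{1-\nu/2}$. Choose a maximal $\varrho$-separated subset $\{x_i\}$ of $\{x\in\Sigma\cap\oB_{1/2}:T(x)\ge j\}$. Let $Q_i$ be the Taylor polynomial of $n(\tau',\cdot)$ at $x_i$, of degree $N-3$. Since $W$ is bounded in $C^{N-2}$ on the tube about $x_i$,
\begin{equation} \label{taylor}
|n(\tau',\cdot)-Q_i|\le Cr(j)^{\nu(N-2)/2}\le Cr(j)^2\qquad\text{on }B(x_i,2\varrho).
\end{equation}
Put
\[
S_j=\bigcup_i\left\{x\in B(x_i,\varrho):|Q_i(x)|<r(j)^{\nu/4}\|Q_i\|\right\}.
\]
There are at most $C\varrho^{-2-d}$ points $x_i$. By Lemma \ref{poly}, $\mu(S_j)\le Cr(j)^{\alpha\nu/4}$. If $\tau_0$ is large then $G=(\Sigma\cap\oB_{1/2})\setminus\bigcup_jS_j$ has positive measure.

Take $x\in G$, a finite $\tau\le T(x)$, and $y$ with $|y-x|\le r=r(\tau)$. We claim that
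\begin{equation} \label{osc}
|z(\tau,y)-z(\tau,x)|\le r^{\nu/5}.
\end{equation}
Let $j=\lfloor\tau\rfloor$. If $(1-\nu)j<\tau_0$ then $[\tau_0,\tau]$ is a window. In this case $|z(\tau_0,y)-z(\tau_0,x)|\le Cr$, and (\ref{shadow}) gives the claim.

Otherwise we use the window $[\tau',\tau]$ with $\tau'=(1-\nu)j$. Choose $i$ with $x\in B(x_i,\varrho)$. Since $x\notin S_j$,
\[
|Q_i(y)-Q_i(x)|\le C\frac r\varrho\|Q_i\|\le Cr^{\nu/4}|Q_i(x)| .
\]
By (\ref{boot}) and (\ref{taylor}), at time $\tau'$ we have
\[
|k(y)-k(x)|\le Cr^\nu,\qquad|n(y)-n(x)|\le Cr^{\nu/4}|n(x)|+Cr^2 .
\]
If $|n(\tau',x)|\ge r$, replace $z(\tau',x)$ and $z(\tau',y)$ by nearest points of $\cA$. If $|n(\tau',x)|<r$, replace them by nearest points of $\cA\cap\{n=0\}$. In both cases the new states are within $Cr$ of the old ones. They satisfy the hypothesis of Lemma \ref{homog}(b) with $Cr^{\nu/4}$ in place of $\epsilon$. That lemma and (\ref{shadow}) bound the left side of (\ref{osc}) by $C\tau r^{\nu/4}+Cr^{1/2}$. This proves the claim.

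Interpolating (\ref{osc}) with the $C^2$-bound, and using (\ref{small}) for the other variables, gives $|\partial W|\le Cr^{\nu/10}$. By (\ref{track}), we also have $\dist(W,\cA_0)\le Cr^{\nu/5}$. Both inequalities in (\ref{boot}) are therefore strict, and Lemma \ref{decay} implies that $T(x)=\infty$.
\end{proof}

\subsection{Kasner-like time intervals}

\begin{proof}[Proof of Proposition \ref{main}]
The mass distribution principle gives $\dim G\ge2+d_M$. Fix $x\in G$. Let $\tau_1<\tau_2<\dots$ be its jump times, finite or infinite in number. They satisfy $\tau_{m+1}\ge(1+\nu)\tau_m$.

Given $\tau$, let $\Delta$ be its distance from $\{\tau_0,\tau_1,\dots\}$, and put $\Delta'=\min(\Delta,\nu\tau/2)$. Note that $\Delta'\ge\nu\Delta/2$. The window $[\tau-\Delta',\tau+\Delta']$ has no jump in its interior. Hence the comparison orbit cannot pass from $\omega=2\omega_1$ to $\omega=\omega_1/2$ in it. As $\dot q\ge c$, this forces $|q|\ge c\Delta'-C$ at time $\tau$. It follows that
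\begin{equation} \label{nsmall}
|n(\tau,x)|\le Ce^{-c\Delta}.
\end{equation}
When $\Delta$ is large, $w=w_0$ and $|p_x(\tau)-p(w)|\le C|n|+Cr^{50}$. Together with (\ref{track}), this gives (\ref{epochs}) with $u=u_\infty(x)$. At a jump, the Hamiltonian constraint gives $R/H^2=|k|^2/\theta^2-1=-\omega_1^2/2+O(r^{50})$. If there are infinitely many jumps, we have verified the conditions of Definition \ref{defosc}.

If there are finitely many, then $n(\tau,x)$ decays exponentially by (\ref{nsmall}). Thus $\partial_\tau k=(1-\theta)k+O(e^{-c\tau})$, and $z(\tau,x)$ converges exponentially to a Kasner equilibrium in $\cA$. Lemma \ref{homog}(a) gives $p_3\le1-2\delta$ there, and Lemma \ref{good} gives convergence of $W$ in $C^1$.

In either case, $\theta\to1$ as $\Delta\to\infty$. Hence there is a sequence of times tending to infinity along which $W$ converges to a Kasner equilibrium with parameter in $\cC_M$. We call these \emph{Kasner times}.

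It remains to check Definition \ref{defbkl}. By (\ref{gauge}), $-3\le\partial_\tau\log L\le-\frac17$. Thus $L/3\le t\le7L$, so $tH$ lies between positive constants and $r=O(t^c)$. Condition (3) follows from (\ref{sys}) and (\ref{small}). A causal curve in the tube has $|dy/d\tau|\le|E|\le Cr^{101}$, which gives (2).

The vacuum curvature is determined by its electric part $\Ric_h+HK-K^2$ and its magnetic part, the covariant curl of $K$. After multiplication by $L^2$, these have the form $U*U+\langle EU\rangle$. Hence $|\Rm|_T\le Ct^{-2}$. Along the Kasner times they converge to $k-k^2\ne0$ and to $0$, respectively. So $L^4R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}$ tends to $8|k-k^2|^2>0$ along these times, which gives (1).
\end{proof}

\begin{remark}
Along these timelines $\limsup t^2R\le0$. The time average of $\theta$ tends to one, so the spatial volume density is $t^{1+o(1)}$. Together with the type-I bound, these are the pointwise forms of the hypotheses in Lott's theorem on Kasner-like time intervals \cite{Lott}.
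\end{remark}

\subsection{Full dimension} \label{s3.6}

Since the datum is smooth, we can repeat the construction at a later time with a larger $M$.

\begin{proposition} \label{full}
For a prepared datum, take $x\in G$ and $M'\ge M$. There is a $\Lambda'$ such that at each sufficiently late Kasner time, the framed datum on $\oB(x,r^3)$, dilated to $\oB$, is $(M',\Lambda',r^{97})$-prepared. Consequently, conclusion (a) of Theorem \ref{thm1} holds for any vacuum datum that has a prepared framing on a coordinate ball.
\end{proposition}

\begin{proof}
By Lemma \ref{energy}, each $C^j$-norm of $W$ is bounded on the tube about $x$, uniformly in time. The dilation replaces $E$ by $r^{-2}\hE$, and each new coordinate derivative is $r^2\partial$. This gives condition (1) of Definition \ref{prep}, and (\ref{small}) gives condition (2). Condition (3) holds at late Kasner times.

Summing (\ref{incr}) gives $|\partial_y\phi|\ge\lambda/2$ at $x$. The inverse branches of $\kappa$ do not expand, so $|\partial_y(w_0(z))|\ge\lambda/2$ there. This gradient is at most $Cr^{-1}$, and it varies by at most $Cr$ on $B(x,r^3)$. After dilation it is therefore nearly constant, with length between $r^4$ and $1$. We have $r^4>(r^{97})^{1/6}$. By (\ref{track}), the value of $w_0(z)$ at the center is within $r^{49}$ of $\cC_M$, so a value in $\cC_M$ is taken near the center. This gives condition (4).

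Proposition \ref{main} now yields BKL timelines over a set of dimension at least $2+d_{M'}$. Their tubes start inside the tube about $x$, so they belong to the same foliated development. Take the union of these sets over all $M'$.
\end{proof}

\section{Generic oscillation} \label{sec4}

In this section we show that generically the convergent timelines form a set of dimension at most two. We put the initial time at $\tau=0$.

\subsection{Variations of the data}

A \emph{variation} of a framed datum is a smooth infinitesimal change of $(h,K,L,e_i)$ that keeps the frame orthonormal and solves the linearized constraints.

\begin{lemma} \label{vary}
Let $D$ be a framed datum on a closed ball $A'$.
\begin{enumerate}
\item[(a)] Any finitely many variations are the derivatives $\partial D_s/\partial s_i$ at $s=0$ of a smooth family of framed data with $D_0=D$.
\item[(b)] If $D_j\to D$ smoothly, then each variation of $D$ is a limit, in any given $C^m$-norm, of variations of the $D_j$.
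\item[(c)] Let $A$ be a smoothly embedded closed ball in the interior of $A'$. A variation defined near $A$ can be approximated in $C^\infty(A)$ by variations on $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lapse and the rotations of the frame are unconstrained, so we only consider $(h,K)$. Embed $A'$ in $S^3$ and extend $(h,K)$ smoothly, ignoring the constraints. Let ${\mathcal G}=(R-|K|^2+H^2,\dv K-dH)$, with linearization ${\mathcal G}'$. For a function $f$ and a vector field $Y$, put
\[
\Theta(f,Y)=\left(fh,\;{\mathcal L}_Yh-\tfrac12(\dv Y)h\right).
\]
The operator ${\mathcal P}={\mathcal G}'\circ\Theta$ has principal part $(-2\triangle f,\triangle Y)$. It is Fredholm on $S^3$, and ${\mathcal P}^*$ has the unique continuation property. Hence its image has a finite dimensional complement ${\mathcal E}$ consisting of smooth sections that vanish on $A'$. In particular, ${\mathcal G}'$ is surjective on smooth sections over $A'$.

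For (a), extend the variations $v_i$ to $S^3$ and use the implicit function theorem in $C^{2,\alpha}$ to solve
\[
{\mathcal G}\Big((h,K)+\sum s_iv_i+\Theta(f,Y)\Big)-{\mathcal G}(h,K)-\sum s_i{\mathcal G}'v_i\in{\mathcal E}
\]
with $(f,Y)=O(|s|^2)$. The family is smooth by elliptic regularity, and it is vacuum on $A'$.

For (b), choose convergent extensions of the $D_j$. The operators ${\mathcal P}_j$ have uniformly bounded right inverses modulo ${\mathcal E}$ in any given H\"older space. If $v$ is the variation then ${\mathcal G}_j'v\to0$ on $A'$. Extend these errors to $S^3$ so that they still tend to zero, and remove them using the right inverses.

Part (c) is a Runge theorem, and we use the duality argument of Lax and Malgrange. Let $\chi$ be a distribution supported in $A$ that annihilates all variations on $A'$. By surjectivity, $\chi=\zeta\circ{\mathcal G}'$ for a distribution $\zeta$ supported in $A'$. Then ${\mathcal P}^*\zeta=0$ on the connected set $S^3\setminus A$. By unique continuation, $\zeta$ is supported in $A$. Thus $\chi$ annihilates every variation defined near $A$, and the Hahn--Banach theorem gives (c).
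\end{proof}

By Lemmas \ref{local} and \ref{vary}(a), variations evolve to variations under the linearization of an admissible flow. The evolution is continuous in $C^\infty$.

\begin{lemma} \label{control}
Consider an admissible flow on a compact tube. Let $A$ be a smoothly embedded closed ball in the interior of its last slice. A variation defined near $A$ can be approximated in $C^\infty(A)$ by evolutions of variations on the first slice. The same holds for two consecutive tubes, if the second starts in the interior of the last slice of the first.
\end{lemma}

\begin{proof}
Choose a slightly thinner concentric tube that is still admissible and whose last slice contains $A$. At any time, a variation on the full slice can be evolved toward smaller $\tau$ on a shrinking domain. For a short time, which is uniform along the tube, this domain contains a neighborhood of the thinner slice. By Lemma \ref{vary}(c), the result can be approximated on the thinner slice by variations on the full slice.

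We start by applying Lemma \ref{vary}(c) to $A$, and reach the first slice in finitely many of these steps. Forward evolution in the thinner tube is continuous and only depends on the values in that tube. The error on $A$ can thus be made arbitrarily small. For two tubes, apply the result twice.
\end{proof}

\subsection{The unstable direction}

Let $W_*$ be a Kasner equilibrium with $k_*=\diag(p_1,p_2,p_3)$ and $p_1<0<p_2\le p_3\le1-2\delta$. If $V$ is a difference of two values of $W$, regarded as a function on $\oB$, let $\pi(V)$ be its $n_{11}$-component at $\xi=0$.

\begin{lemma} \label{cone}
There is an $m$ such that for each $\gamma>0$ there is an $\epsilon_1>0$ with the following property. Let $W$ and $W'$ be admissible flows on tubes of rate $\delta$ over $[0,\infty)$, both within $\epsilon_1$ of $W_*$ in $C^{m+1}$ at all times. Then $V=W-W'$ satisfies
\[
|\pi(V(0))|\le\gamma\|V(0)\|_{H^m}.
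\]
\end{lemma}

\begin{proof}
Write $\|\cdot\|$ for the $H^m$-norm. Subtracting the equations (\ref{resc}) gives a linear system for $V$. Apart from the term $\delta\xi\cdot\partial$, its coefficients are within $O(\epsilon_1)$ of constants in $C^m$, and its first order coefficients are $O(\epsilon_1)$. For $j\le m$, we obtain
\[
\tfrac{d}{d\tau}\|\partial^jV\|_{L^2}\le(A-j\delta)\|\partial^jV\|_{L^2}+C_m\epsilon_1\|V\|,
\]
with $A$ independent of $j$ and $m$. Fix $m\ge3$ with $m\delta\ge A$. On $[0,T]$ we then have $\|V\|\le C_T\|V(0)\|$ and $\|\partial^mV\|_{L^2}\le(1+C_T\epsilon_1)\|V(0)\|$.

Next use (\ref{sys}). It gives $(\partial_\tau+\delta\xi\cdot\partial)V={\mathsf L}V+O(\epsilon_1\|V\|)$ pointwise. The constant matrix ${\mathsf L}$ is block diagonal and diagonalizable. Its eigenvalues are $0$ and $-1$ on $k$, then $-(p_i+p_j)$ on $n_{ij}$, then $p_i-1$ on $a$ and $b$, and $p_i-1+\delta$ on $\hE$. The only positive one is $\varsigma=-2p_1$. Its eigenvector $V_*$ has $n=\diag(1,0,0)$ and no other components. Integration gives
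\[
V(T,\xi)=e^{T{\mathsf L}}V(0,e^{-\delta T}\xi)+O(C_T\epsilon_1\|V(0)\|).
\]
Combining this with the bound on $\partial^mV$, we get
\[
\|V(T)-e^{\varsigma T}\pi(V(0))V_*\|\le\big(Ce^{(\varsigma-\delta)T}+C+C_T\epsilon_1\big)\|V(0)\| .
\]
By choosing $T$ large and then $\epsilon_1$ small, we make the coefficient on the right an arbitrarily small multiple of $e^{\varsigma T}$.

We may assume that $2\gamma\|V_*\|<1$. Suppose that $|\pi(V(0))|>\gamma\|V(0)\|$. Then the same inequality holds at time $T$, and $|\pi(V(T))|\ge2|\pi(V(0))|$. Iteration contradicts the boundedness of $V$.
\end{proof}

\subsection{Convergent timelines}

Let ${\mathcal D}$ be the space of framed data on $\oB$. Let $\bp=(\tau_1,r_1,\delta,l)$ be a quadruple of positive rationals with $\delta\le1$. Consider the pairs $(D,x)\in{\mathcal D}\times\oB$ that satisfy two conditions.
\begin{enumerate}
\item[(i)] The datum $D$ has an admissible flow on some tube over $[0,\tau_1]$ that starts inside $B_{3/4}$, and whose last slice contains $\oB(x,r_1)$ in its interior.
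\item[(ii)] The flow continues from $\oB(x,r_1)$ on the infinite tube of rate $\delta$. There it satisfies $|\hE|\le c_0\delta/2$ and $\|W-W_*\|_{C^1}\le le^{-\tau/l}$, for some Kasner equilibrium $W_*$ with $p_3\le1-2\delta$.
\end{enumerate}
Call this set $\cY_\bp$, and let $\cY_\bp(D)$ be its fiber over $D$. The fiber only depends on the restriction of $D$ to $B_{3/4}$. Each nonoscillatory timeline from Propositions \ref{main} and \ref{full} gives a point of some $\cY_\bp(D)$; we just start its tube slightly later and make it slightly thinner.

Condition (i) is open. Lemma \ref{energy} and the Arzel\`a--Ascoli theorem show that (ii) is closed relative to (i). Hence $\cY_\bp$ is a countable union of closed sets.

\begin{proposition} \label{transv}
Let $Q\subset\cY_\bp(D)$ be compact. There are a neighborhood $O$ of $Q$ and framed data $D_j\to D$ such that each $\cY_\bp(D_j)\cap O$ has finite two dimensional Hausdorff measure.
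\end{proposition}

\begin{proof}
Fix $x_0\in Q$, with limit $W_*$. After a constant rotation of the frame, $k_*$ is diagonal. By Lemma \ref{energy} and interpolation, the convergence in (ii) holds in every $C^j$. For each $j$, its rate is uniform over the points of $\cY_\bp$ near $(D,x_0)$.

\smallskip
\emph{Step 1: The model.} For $\Lambda>0$, consider the Kasner datum with $L=1$, $e_i=\Lambda^{-1}\partial_i$ and $K=k_*$. Replace $e_3$ by $\Lambda^{-1}\partial_3+s\xi_2\partial_1$, keeping $L$ and the frame components of $K$ fixed. Then $n=\diag(s,0,0)$ and $a=b=0$, so the constraints hold up to $O(s^2)$. The derivative at $s=0$ is a variation. The corresponding change $V_0$ of $(U,E)$ on $\oB$ is independent of $\Lambda$, and $\pi(V_0)=1$. With $m$ from Lemma \ref{cone}, choose $\gamma$ so that $2\gamma\|V_0\|_{H^m}<1$, and take the corresponding $\epsilon_1<c_0\delta$. We then fix $\Lambda$ large in terms of $\epsilon_1$, $m$ and $\delta$.

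\smallskip
\emph{Step 2: A chart at the horizon scale.} For large $\tau$ and $\xi\in B_{20}$, let $\Psi_\tau(\xi)$ be the image of $x_0$ under the time-one flow of the spatial vector field $\Lambda\sum_i\xi_iE_i(\tau)$. Since $\hE\to0$ smoothly, the maps $(\Psi_\tau-x_0)/r(\tau)$ tend to zero smoothly. The structure functions of the frame $\{E_i\}$ are linear in $(n,a,b)$, so their pullbacks also tend to zero smoothly. Cartan's structure equations along rays then show that the pullback of the dual coframe tends smoothly to $\{\Lambda\,d\xi_i\}$. In particular, $\Psi_\tau$ is an immersion.

We need it to be an embedding. The frame $E(\tau+1)$ is obtained from $E(\tau)$ by a matrix close to $e^{k_*-I}$, whose norm is at most $e^{-2\delta}$. Suppose that $\Psi_\tau$ is injective on $B_\rho$, where $\rho\le4$. Comparing lengths of rays shows that $\Psi_{\tau+1}(B_{\rho e^\delta})\subset\Psi_\tau(B_\rho)$. The differential of $\Psi_\tau^{-1}\circ\Psi_{\tau+1}$ is close to the constant $e^{k_*-I}$. Hence $\Psi_{\tau+1}$ is injective on $B_{\rho e^\delta}$. Starting with a small $\rho$ and iterating, we find arbitrarily large times $\tau_2$ for which $\Psi=\Psi_{\tau_2}$ embeds $B_4$.

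As $\tau_2\to\infty$, the framed datum at time $\tau_2$, written in this chart and rescaled so that $L(\tau_2,x_0)=1$, converges smoothly on $\oB_3$ to the model datum.

\smallskip
\emph{Step 3: Comparing convergent timelines.} For $D'$ near $D$ and $x'$ near $x_0$, express the flow of $D'$ in the chart $\Psi$. Let ${\mathcal W}(D',x')\in H^m(\oB)$ be the value of $(U,E)$ at time $\tau_2$ on the unit ball about $\Psi^{-1}(x')$.

Suppose that $(D',x')\in\cY_\bp$. Consider the tube in the new chart with center $\Psi^{-1}(x')$ and radius $e^{-\delta(\tau-\tau_2)}$. By Step 2, it lies in the original tube about $x'$, and the change of rescaled coordinates is uniformly small in $C^{m+1}$. Thus $U$ is as close as we wish to $U_*$ in $C^{m+1}$ on the new tube, for all $\tau\ge\tau_2$. For this we first take $\tau_2$ large and then take $(D',x')$ close to $(D,x_0)$; the two limiting equilibria are then close, by (ii). The new $\hE$ starts close to $\Lambda^{-1}I$. It solves (\ref{resc}) with $P+\delta\le-\delta/2$, so its $C^{m+1}$-norm stays below $C(m,\delta)\Lambda^{-1}$.

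Lemma \ref{cone} therefore applies. For any two points of $\cY_\bp$ in a neighborhood of $(D,x_0)$, the difference $\Delta{\mathcal W}$ of the values of ${\mathcal W}$ satisfies
\begin{equation} \label{nocone}
|\pi(\Delta{\mathcal W})|\le\gamma\|\Delta{\mathcal W}\|_{H^m}.
\end{equation}

On the other hand, for large $\tau_2$, Lemma \ref{vary}(b) gives a variation on $\Psi(\oB_3)$ that is close to the model variation. By Lemma \ref{control}, it can be approximated on $\Psi(\oB_2)$ by the evolution of a variation $\dot D$ of $D$. Hence the derivative $\dot{\mathcal W}$ in the direction $\dot D$ satisfies
\begin{equation} \label{incone}
|\pi(\dot{\mathcal W})|>2\gamma\|\dot{\mathcal W}\|_{H^m}
\end{equation}
at $(D,x)$, for all $x$ in a neighborhood of $x_0$.

\smallskip
\emph{Step 4: Slicing.} Cover $Q$ by finitely many neighborhoods on which (\ref{nocone}) and (\ref{incone}) are valid. By Lemma \ref{vary}(a), the corresponding variations are the coordinate derivatives of a family $D_s$, with $s$ near $0\in\R^j$. Each map $(s,x)\mapsto{\mathcal W}(D_s,x)$ is $C^1$.

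Near a point of $\{0\}\times Q$, inequality (\ref{incone}) holds for one of the derivatives, say $\partial_{s_1}$. For two nearby points of the set $\{(s,x):x\in\cY_\bp(D_s)\}$, inequality (\ref{nocone}) then gives
\[
|\Delta s_1|\le C\big(|\Delta s_2|+\dots+|\Delta s_j|+|\Delta x|\big).
\]
So the set is locally contained in a Lipschitz hypersurface of $\R^j\times\R^3$. It therefore has finite $(j+2)$-dimensional measure in a product neighborhood of $\{0\}\times Q$. By Eilenberg's inequality \cite[2.10.25]{Federer}, its slice over almost every small $s$ has finite two dimensional measure.
\end{proof}

To pass from a ball to $X$, we use localized gluing. Recall that Killing initial data (KIDs) on an open set are the solutions there of the adjoint of the linearized constraint equations. We use the following theorem of Corvino--Schoen and Chru\'sciel--Delay \cite{CS,CD}. Suppose that a vacuum datum has no nonzero KIDs on a relatively compact smooth domain $\Omega$. Consider smooth pairs $(h_j,K_j)$ that converge smoothly to it and are vacuum outside a fixed compact subset of $\Omega$. Then for large $j$ they can be made vacuum by smooth corrections supported in $\overline\Omega$, which tend to zero in any prescribed $C^m$-norm.

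\begin{proposition} \label{generic}
Let $\cU\subset\cV(X)$ be open, and let $\oB\subset X$ be a coordinate ball on which every datum in $\cU$ has a prepared framing. Suppose that the data without nonzero KIDs on $\Omega=B\setminus\oB_{3/4}$ are dense in $\cU$. Then both conclusions of Theorem \ref{thm1} hold for $\cU$.
\end{proposition}

\begin{proof}
Conclusion (a) is Proposition \ref{full}. Using the Gram--Schmidt process, parametrize the framings by ${\mathcal F}=C^\infty(\oB,(0,\infty)\times\operatorname{O}(3))$. The preimage of $\cY_\bp$ in $(\cU\times{\mathcal F})\times\oB$ is a countable union of closed sets. Let $\cY$ be one of them. Its fibers $\cY(D)$ are compact and upper semicontinuous in $D$. For each positive integer $i$, the set
\[
\left\{D\in\cU\times{\mathcal F}:{\mathcal H}_\infty^{2+1/i}(\cY(D))<1/i\right\}
\]
is therefore open, where ${\mathcal H}_\infty$ denotes Hausdorff content.

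This set is also dense. Take $D$ without KIDs on $\Omega$, and apply Proposition \ref{transv} with $Q=\cY(D)$. Join $D_j$ to $D$ by a cutoff within $\Omega$, and restore the constraints by gluing. After passing to a subsequence, we get elements $D_j'\to D$ of $\cU\times{\mathcal F}$ that agree with $D_j$ on $B_{3/4}$. For large $j$, we have $\cY(D_j')\subset\cY_\bp(D_j)\cap O$, and this set has zero content.

It follows that $\dim\bigcup_\bp\cY_\bp(D)\le2$ on a residual subset of $\cU\times{\mathcal F}$. By the Kuratowski--Ulam theorem, there is a residual $\cU'\subset\cU$ over whose points this holds for a dense set of framings. The prepared framings form a nonempty open set, so one of them has this property. We use it in Proposition \ref{full} to obtain (b).
\end{proof}

\section{Examples} \label{sec5}

\begin{lemma} \label{limit}
Suppose that a sequence of framed data on an open subset of $\R^3$ has $(n,a,b,E)\to0$ and $k\to k_\infty$ smoothly on compact sets. Suppose that $\Tr k_\infty=|k_\infty|^2=1$, and that $\det k_\infty$ is not locally constant. Then on a fixed small ball, dilated to $\oB$, all but finitely many of the data are prepared, with the same $M$.
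\end{lemma}

\begin{proof}
Among symmetric matrices with $\Tr k=|k|^2=1$, those with a repeated eigenvalue are exactly the extrema of the determinant. Near a point where $d(\det k_\infty)\ne0$, the eigenvalues of $k_\infty$ are thus $p(u)$, for a smooth function $u>1$ with $du\ne0$. Since $\bigcup_M\cC_M$ is dense in $(1,\infty)$, there is a nearby point at which $u$ lies in some $\cC_M$. Choose a small ball about it. After dilation, conditions (1), (3) and (4) of Definition \ref{prep} hold far out in the sequence, with fixed $\Lambda$ and $\ell$. Condition (2) holds with $\epsilon\to0$.
\end{proof}

\begin{example} \label{cmc}
Consider the data (\ref{conf}) under the hypothesis of Theorem \ref{thm2}. Put $\psi=H^{-1/6}\varphi$ and $\varepsilon=H^{-2/3}$. The Lichnerowicz equation becomes
\begin{equation} \label{lich}
\varepsilon^2(-8\triangle_{\bar h}+R_{\bar h})\varphi=|\sigma|^2\varphi^{-7}-\tfrac23\varphi^5 .
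\end{equation}
The right side is strictly decreasing in $\varphi$. Where $\sigma\ne0$, it vanishes at $\varphi_0=(\frac32|\sigma|^2)^{1/12}$. We claim that $\varphi\to\varphi_0$ smoothly on compact subsets of $\{\sigma\ne0\}$ as $H\to\infty$.

The maximum principle bounds $\varphi$ above on $X$. On a closed ball where $\sigma\ne0$, take a smooth $f<\varphi_0$ that is negative on the boundary. At a negative minimum of $\varphi-f$, the left side of (\ref{lich}) is at most $C\varepsilon^2$, while the right side exceeds a positive constant. Thus $\varphi\ge f$ for small $\varepsilon$. The same argument works from above, with $f>\varphi_0$ large on the boundary. This gives locally uniform convergence.

Given $j$, solve (\ref{lich}) up to $O(\varepsilon^{2j})$ by a finite series $\varphi_0+\varepsilon^2\varphi_1+\cdots$. The difference $v$ between $\varphi$ and this series satisfies $-8\varepsilon^2\triangle v+cv=O(\varepsilon^{2j})$, where the function $c$ has a uniform positive lower bound. The maximum principle gives $v=O(\varepsilon^{2j})$ on smaller balls. Interior estimates on balls of radius $\varepsilon$ give $\|\varphi\|_{C^m}=O(\varepsilon^{-m})$. Since $j$ is arbitrary, interpolation proves the claim.

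Take $L=1/H$ and $e_i=\psi^{-2}\bar e_i$, where $\{\bar e_i\}$ is a local $\bar h$-orthonormal frame. Then $E_i=\varepsilon\varphi^{-2}\bar e_i$ and $a=0$, while $n,b=O(\varepsilon)$ with all derivatives. Also
\[
k=\tfrac13I+\varphi^{-6}\sigma\longrightarrow\tfrac13I+\sqrt{\tfrac23}\,\frac{\sigma}{|\sigma|},
\]
where the components of $\sigma$ refer to $\{\bar e_i\}$. By Lemma \ref{limit}, for large $H$ the datum $D_H$ has a prepared framing on a fixed ball.
\end{example}

We use the following results of Beig, Chru\'sciel and Schoen \cite[Proposition 4.2 and Theorems 1.2, 1.3, 2.1]{BCS}. The absence of nonzero KIDs on a domain is an open condition in the $C^2$-topology. A vacuum datum without nonzero global KIDs can be approximated by vacuum data that have none on any neighborhood of a given point. There are asymptotically flat vacuum data on $\R^3$ without nonzero global KIDs. Finally, a metric can be perturbed in any given open set so that it has no nonzero conformal Killing field.

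\begin{proof}[Proof of Theorem \ref{thm2}]
Preparedness is an open condition on finitely many derivatives. The first assertion follows from Example \ref{cmc} and Proposition \ref{full}.

Suppose that $\bar h$ has no nonzero conformal Killing field. Since $H$ is constant, the lapse $f$ of a global KID of $D_H$ satisfies $\triangle f=|K|^2f$, and so vanishes. The shift is then a Killing field of $\psi^4\bar h$, so it also vanishes. Thus $D_H$ and all nearby data have no global KIDs. By \cite{BCS}, the hypothesis of Proposition \ref{generic} holds on a neighborhood of $D_H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $X$ be closed. Choose $\bar h$ to be Euclidean on a small ball and to have no nonzero conformal Killing field on $X$. On the ball, $\diag(2,-1+x^1,-1-x^1)$ is trace-free and divergence-free, and its normalized determinant is nonconstant. The linearized Cotton--York operator maps the symmetric tensors on a Euclidean ball onto the trace-free divergence-free ones \cite{Beig}. Cut off a preimage of this tensor and apply the operator again. We obtain a compactly supported $\sigma$ to which Theorem \ref{thm2} applies.

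Now let $X=\R^3$. Start with the construction just given on $S^3$. By \cite{BCS}, we can perturb it to have no KIDs on the annulus $\Omega\subset B$, and none on a ball $\Omega_1$ disjoint from $\oB$. Take also an asymptotically flat vacuum datum on $\R^3$ with no KIDs on a ball $\Omega_2$. By the theorem of Chru\'sciel, Isenberg and Pollack \cite[Theorem 1.1]{CIP}, there is a vacuum datum on the connected sum $S^3\#\R^3\cong\R^3$ that agrees with the given data outside $\Omega_1\cup\Omega_2$. Proposition \ref{generic} applies to a neighborhood of it.
\end{proof}

\begin{example}
Consider a polarized Gowdy spacetime on $T^3$,
\[
g=e^{2A}(-ds^2+d\vartheta^2)+s\left(e^Vdx^2+e^{-V}dy^2\right).
\]
As $s\to0$, one has $V\sim-v(\vartheta)\log s$ and $A\sim\frac14(v(\vartheta)^2-1)\log s$, with expansions that can be differentiated \cite{IM}. Suppose that $v$ is not constant. Frame the slices by $L=1/H$ and the normalized coordinate fields. Where $v\ne\pm1$, the quantities $E$, $n$, $a$ and $b$ decay like powers of $s$, and $k$ converges to a field of Kasner matrices with nonconstant exponents. Lemma \ref{limit} applies. By Cauchy stability, every small smooth vacuum perturbation, with or without symmetry, has BKL timelines over a set of dimension three in a slice near the singularity.

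For the Gowdy spacetime itself the exponents converge. This indicates why oscillation is asserted only for generic data, although curvature blowup holds for all data in the open set.
\end{example}

\begin{thebibliography}{99}

\bibitem{Beguin} F. B\'eguin, Aperiodic oscillatory asymptotic behavior for some Bianchi spacetimes, Class. Quantum Grav. 27 (2010).

\bibitem{BD} F. B\'eguin and T. Dutilleul, Chaotic dynamics of spatially homogeneous spacetimes, Comm. Math. Phys. 399 (2023).

\bibitem{Beig} R. Beig, TT-tensors and conformally flat structures on 3-manifolds, Banach Center Publ. 41 (1997).

\bibitem{BCS} R. Beig, P. Chru\'sciel and R. Schoen, KIDs are non-generic, Ann. Henri Poincar\'e 6 (2005).

\bibitem{BKL1} V. Belinskii, I. Khalatnikov and E. Lifshitz, Oscillatory approach to a singular point in the relativistic cosmology, Adv. Phys. 19 (1970).

\bibitem{BKL2} V. Belinskii, I. Khalatnikov and E. Lifshitz, A general solution of the Einstein equations with a time singularity, Adv. Phys. 31 (1982).

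\bibitem{BM} B. Berger and V. Moncrief, Exact U(1) symmetric cosmologies with local Mixmaster dynamics, Phys. Rev. D 62 (2000).

\bibitem{BO} F. Beyer and T. Oliynyk, Localized big bang stability for the Einstein-scalar field equations, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{BMSS} C. Bona, J. Mass\'o, E. Seidel and J. Stela, New formalism for numerical relativity, Phys. Rev. Lett. 75 (1995).

\bibitem{Brehm} B. Brehm, Bianchi VIII and IX vacuum cosmologies: Almost every solution forms particle horizons and converges to the Mixmaster attractor, arXiv:1606.08058.

\bibitem{CD} P. Chru\'sciel and E. Delay, On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications, M\'em. Soc. Math. Fr. 94 (2003).

\bibitem{CIP} P. Chru\'sciel, J. Isenberg and D. Pollack, Initial data engineering, Comm. Math. Phys. 257 (2005).

\bibitem{CS} J. Corvino and R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, J. Differential Geom. 73 (2006).

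\bibitem{Federer} H. Federer, Geometric Measure Theory, Springer (1969).

\bibitem{FL} G. Fournodavlos and J. Luk, Asymptotically Kasner-like singularities, Amer. J. Math. 145 (2023).

\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, Stable big bang formation for Einstein's equations: The complete sub-critical regime, J. Amer. Math. Soc. 36 (2023).

\bibitem{FG} A. Franco-Grisales, Localized formation of quiescent big bang singularities, arXiv:2604.02104.

\bibitem{GG} D. Garfinkle and C. Gundlach, Well-posedness of the scale-invariant tetrad formulation of the vacuum Einstein equations, Class. Quantum Grav. 22 (2005).

\bibitem{Isenberg} J. Isenberg, Constant mean curvature solutions of the Einstein constraint equations on closed manifolds, Class. Quantum Grav. 12 (1995).

\bibitem{IM} J. Isenberg and V. Moncrief, Asymptotic behavior of the gravitational field and the nature of singularities in Gowdy spacetimes, Ann. Physics 199 (1990).

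\bibitem{Jarnik} V. Jarn\'ik, Zur metrischen Theorie der diophantischen Approximationen, Prace Mat.-Fiz. 36 (1928--29).

\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, On fractal measures and Diophantine approximation, Selecta Math. 10 (2004).

\bibitem{Li1} W. Li, BKL bounces outside homogeneity: Gowdy symmetric spacetimes, arXiv:2408.12427.

\bibitem{Li2} W. Li, BKL bounces outside homogeneity: Einstein-Maxwell-scalar field in surface symmetry, arXiv:2408.12434.

\bibitem{LHWG} S. Liebscher, J. H\"arterich, K. Webster and M. Georgi, Ancient dynamics in Bianchi models: Approach to periodic cycles, Comm. Math. Phys. 305 (2011).

\bibitem{Lott} J. Lott, Kasner-like regions near crushing singularities, Class. Quantum Grav. 38 (2021).

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, Dimensions and measures in infinite iterated function systems, Proc. London Math. Soc. 73 (1996).

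\bibitem{OPR} H. Oude Groeniger, O. Petersen and H. Ringstr\"om, Formation of quiescent big bang singularities, arXiv:2309.11370.

\bibitem{Petersen} O. Petersen, The linear instability of Kasner spacetimes, arXiv:2609.20809.

\bibitem{RT} M. Reiterer and E. Trubowitz, The BKL conjectures for spatially homogeneous spacetimes, arXiv:1005.4908.

\bibitem{Ring1} H. Ringstr\"om, The Bianchi IX attractor, Ann. Henri Poincar\'e 2 (2001).

\bibitem{Ring2} H. Ringstr\"om, On the geometry of silent and anisotropic big bang singularities, arXiv:2101.04955.

\bibitem{UEWE} C. Uggla, H. van Elst, J. Wainwright and G. Ellis, Past attractor in inhomogeneous cosmology, Phys. Rev. D 68 (2003).

\bibitem{Yomdin} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
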